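\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\W}{\mathcal W}

\begin{document}

\title[Local rigidity on wonderful varieties and projective spaces]
{Local rigidity of lattice actions on wonderful varieties and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a semisimple group of real rank at least $2$. We prove that the action of $\Gamma$ on the real points of an attracting wonderful variety is $C^\infty$ locally rigid. For split groups this covers every wonderful variety defined over $\R$. We prove the same for the projective space of any irreducible proximal representation whose image has dimension greater than $3$. This extends the local rigidity found by Kanai and Katok--Spatzier on flag manifolds to non-homogeneous varieties, including varieties with infinitely many orbits.
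\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lattice of $SL_n(\R)$ acts on the projective space $\R\PP^{n-1}$. It also acts on the projective space of quadrics, on the variety of complete quadrics, and on the projective space of forms of any degree. Such an action is called locally rigid if every nearby action by diffeomorphisms is smoothly conjugate to it. Deciding which algebraic actions of lattices are locally rigid is one of the basic problems of the Zimmer programme (\textit{see} the survey \cite{Fi}).

For affine actions on compact homogeneous spaces, local rigidity was proved by Fisher and Margulis \cite{FMa}. Projective actions preserve no volume and require other methods. Kanai \cite{Ka} treated cocompact lattices acting on $\R\PP^{n-1}$ for large $n$. Katok and Spatzier (\cite{KS}, Theorem~17) treated all irreducible cocompact lattices of higher rank acting on flag manifolds. Brown, Rodriguez Hertz and Wang \cite{BRW} have since included non-cocompact lattices and weaker topologies, and $C^0$ perturbations are studied in \cite{CINS}.

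In these theorems on projective actions, the ambient group is transitive. We know of no published local rigidity theorem for a higher rank lattice acting on a non-homogeneous projective variety. Such actions can in fact be flexible, as the induced actions of Stuck \cite{Stu} and the examples of Fisher and Melnick \cite{FMe} show.

In this paper we prove local rigidity for two families of non-homogeneous varieties (Theorem~\ref{main}). The first consists of wonderful varieties, such as complete quadrics and the other compactifications of De Concini and Procesi \cite{DP}. Flag manifolds are the wonderful varieties of rank $0$. The second consists of projective spaces of irreducible proximal representations. For instance, a cocompact lattice of $SL_n(\R)$, $n\geq3$, acts locally rigidly on $\PP(V)$ for every non-trivial irreducible representation $V$.

We attach to a perturbed action a finite-dimensional invariant, namely a realisation of the Lie algebra by homogeneous polynomial vector fields. We then show that neither this invariant nor the gluing of the corresponding charts can be deformed. The construction of the invariant borrows from Ghys \cite{Gh} and Katok--Spatzier the use of the suspension. It borrows from \cite{KS,GK} the use of non-stationary normal forms and of transitivity along the walls of a Weyl chamber. Sinks are also used in \cite{GS}, for a different purpose. For wonderful varieties, the rigidity of the invariant rests on a finiteness theorem of Alexeev and Brion \cite{AB}. For projective spaces we use a cohomology computation and Bertini's theorem.

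\smallbreak\noindent\textbf{Organisation of the paper.}
The second section introduces attracting varieties and the two families above. In the third we define graded realisations and give a criterion for conjugacy. The fourth section states the main result, and the fifth contains the proofs. The tools from dynamics are collected in the appendix.

\smallbreak\noindent\textbf{Main notation.}
Throughout, $\bG$ is a connected semisimple algebraic group defined over $\R$, and $G=\bG(\R)^\circ$ has Lie algebra $\g$. We assume that $G$ has no compact factor and has real rank at least $2$. The lattice $\Gamma\subset G$ is irreducible and cocompact. Algebraic groups and varieties are identified with their complex points.

Fix opposite minimal parabolic $\R$-subgroups $\bP$ and $\bP^-$. Let $A$ be the identity component of the real points of the maximal split torus of $\bP\cap\bP^-$. Let $N$ be the group of real points of the unipotent radical of $\bP$, and $A^+$ the corresponding open Weyl chamber. The restricted root spaces are denoted by $\g_\alpha$, and $a^\chi=e^{\chi(\log a)}$. Fix a compact torus $T_c$ commuting with $A$ such that $T_cA$ is Zariski dense in a maximal torus $\bT$.

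A \textit{root element} is an element $\exp\xi$ with $\xi\in\g_{\pm\alpha}$ and $\alpha$ simple. The spaces $\g_{\pm\alpha}$ generate $\g$, so the root elements generate $G$.

\section{Attracting varieties}

\subsection{Definitions}

Let $X$ be a smooth irreducible projective $\bG$-variety of dimension $n$, with $X$ and the action defined over $\R$. Set $M=X(\R)$.

\begin{definition}
The variety $X$ is \textit{attracting} if it has a real point $z$, fixed by $\bP$, such that
\smallbreak\noindent{\rm(i)}\enspace
the elements of $A^+$ contract $T_zX$,
\smallbreak\noindent{\rm(ii)}\enspace
$\bG z$ is the only closed orbit of $X$.
\end{definition}

\paragraph{\textbf{The big cell.}}
Let $X$ be attracting and $a\in A^+$. By \cite{BB}, the points $x$ with $a^kx\to z$ form a Zariski open subset $U$, independent of $a$ and $\bT$-equivariantly isomorphic to $T_zX$. The isomorphism is given by any $\bT$-equivariant lift of $T_z^*X$ to $\C[U]$, so we can choose it over $\R$. We thus identify $U_\R=U\cap M$ with $\R^n$, in such a way that $z=0$, the torus $T_c$ acts linearly and $A$ acts diagonally.

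The set $U$ is stable under $\bP^-$. It meets every $\bG$-orbit, because every orbit closure contains $z$. Hence, for each $x\in M$,
$$
\Omega_x=\{g\in G: g^{-1}x\in U\}
$$
is a dense open semi-algebraic subset of $G$.

\subsection{Wonderful varieties}\label{wonderful}

The variety $X$ is \textit{wonderful of rank $d$} if it contains smooth prime divisors $X_1,\dots,X_d$, with normal crossings and non-empty intersection, such that the orbit closures are exactly the sets $\bigcap_{i\in I}X_i$ for $I\subset\{1,\dots,d\}$. Such a variety is spherical, that is, a Borel subgroup has an open orbit in it \cite{Lu}. A subgroup $\mathbf H$ is called spherical when $\bG/\mathbf H$ is. We need three known facts.

\smallbreak\noindent(W1)\enspace
The isotropy algebra of a point of the open orbit is its own normaliser in $\g_\C$ (\textit{see} \cite{BP}, Section~5). In particular, $X$ has no non-zero $\bG$-invariant vector field.

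\smallbreak\noindent(W2)\enspace
The group $\bG$ has only finitely many conjugacy classes of spherical subgroups of finite index in their normaliser (\cite{AB}, Section~3).

\smallbreak\noindent(W3)\enspace
Let $X$ be wonderful and attracting. By the local structure theorem (\cite{BLV,Lu}), there are a unipotent subgroup $\bQ$ normalised by $\bT$ and a $\bT$-stable subvariety $\Sigma\cong\C^d$ through $z$ such that the action map $\bQ\times\Sigma\to U$ is an isomorphism. The coordinates $s_1,\dots,s_d$ of $\Sigma$ are $\bT$-eigenfunctions with linearly independent weights. Seen as a $\bQ$-invariant function on $U$, each $s_i$ is an equation of $X_i\cap U$.
\smallbreak

If $\bG$ is split, every wonderful variety defined over $\R$ is attracting. Indeed, its unique $\bP$-fixed point is real, and the tangent weights there are negative roots and negatives of spherical roots. For arbitrary $G$, the De Concini--Procesi compactification attached to a Cartan involution of the adjoint group is attracting. Its tangent weights are the negative restricted roots and the $-2\alpha$ with $\alpha$ simple \cite{DP}.

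\subsection{Projective spaces}\label{projective}

Let $V$ be a non-trivial irreducible real representation of $\bG$, with highest restricted weight $\lambda$. It is called \textit{proximal} if $\dim V_\lambda=1$. This is automatic when $\bG$ is split.

A proximal $V$ is absolutely irreducible, since its endomorphisms preserve the line $V_\lambda$. It follows that $X=\PP(V_\C)$ is attracting, with $z=V_\lambda$, and that it has no non-zero invariant vector field.

Let $\ell$ be a non-zero linear form vanishing on the weight spaces other than $V_\lambda$. The big cell is the complement of the hyperplane $D=\PP(\ker\ell)$. Denote by
$$
\mathcal F=\bG[\ell]\subset\PP(V_\C^*)
$$
the closed orbit in the dual space. We have $\dim\mathcal F\geq2$ unless the image of $G$ in $GL(V)$ is locally isomorphic to $SL_2(\R)$.

\section{Graded realisations}

In this section $X$ is attracting.

\subsection{Homogeneous vector fields}

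Let $\W$ be the space of polynomial vector fields on $U_\R=\R^n$. We choose the sign of its bracket so that the infinitesimal action $Y^0\colon\g\to\W$ is a homomorphism. Set
$$
\W_\chi=\{\zeta\in\W: a_*\zeta=a^\chi\zeta\mbox{ for all }a\in A\}.
$$
Since $A^+$ contracts $\R^n$, these spaces are finite-dimensional. A smooth vector field satisfying the same equation is polynomial: a Taylor remainder of high order also satisfies it, and iteration shows that this remainder vanishes.

For the same reason, smooth maps $\R^n\to\R^n$ commuting with $A$ are polynomial of bounded degree. Such a map is an automorphism as soon as its differential at $0$ is invertible. The same holds for holomorphic maps of $\C^n$. The real automorphisms of this kind form a Lie group $\mathcal R$ with Lie algebra $\W_0$.

\begin{definition}
A \textit{graded realisation} is a homomorphism of Lie algebras $Y\colon\g\to\W$ such that $Y(\g_\chi)\subset\W_\chi$ for all $\chi$, including $\chi=0$.
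\end{definition}

\begin{lemma}\label{centraliser}
Suppose $X$ has no non-zero $\bG$-invariant vector field. Then no non-zero element of $\W_0$ commutes with $Y^0(\mathfrak n)$.
\end{lemma}

\begin{proof}
Such an element $\zeta$ is an $N$-invariant rational vector field on $X$. Its polar divisor is a union of components of $X\setminus U$, so it is stable under both $N$ and $\bP^-$. It is therefore $\bG$-stable. As it misses $U$, it is empty.

So $\zeta$ lies in the finite-dimensional $\g$-module of regular vector fields, and it is killed by $\mathfrak a+\mathfrak n$. Any non-zero $f\in\g_{-\alpha}$, $\alpha>0$, belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\g_\alpha$ and $h\in\mathfrak a$. Hence $f$ kills $\zeta$ too. Thus $\zeta$ is invariant, and $\zeta=0$.
\end{proof}

\subsection{The graded realisation of a perturbation}

A \textit{perturbation} is a sequence of homomorphisms $\rho_j\colon\Gamma\to\mathrm{Diff}^\infty(M)$ such that, for every $\gamma$, the map $\rho_j(\gamma)$ tends to the standard action of $\gamma$.

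\textit{From now on the index $j$ is omitted, and all assertions are made for $j$ large enough. The words ``tends to'' refer to $j\to\infty$. Convergence and continuity of families of smooth maps are understood in the $C^\infty$ topology on compact sets.}

\begin{definition}
A \textit{normal form} of a perturbation $\rho$ consists of
\smallbreak\noindent{\rm(i)}\enspace
a smooth action $\sigma\colon G\times M\to M$ which extends $\rho$ and tends to the standard action,
\smallbreak\noindent{\rm(ii)}\enspace
a smooth open embedding $\phi\colon U_\R\to M$ which tends to the inclusion and satisfies $\sigma(t)\phi=\phi\,t$ for all $t\in T_cA$.
\end{definition}

\begin{proposition}\label{normalform}
If $X$ has no non-zero $\bG$-invariant vector field, every perturbation has a normal form.
\end{proposition}

The proof is given in Section~\ref{proofnormal}. Given a normal form, pull back the infinitesimal action of $\sigma$ by $\phi$. The result is a graded realisation $Y$. It tends to $Y^0$ and agrees with $Y^0$ on the Lie algebra of $T_cA$.

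\subsection{A criterion for conjugacy}

Consider the following condition on a normal form.

\smallbreak\noindent(A)\enspace
There is $\kappa\in\mathcal R$, tending to the identity, with $\kappa_*Y^0=Y$.
\smallbreak

If (A) holds, the embedding $h=\phi\kappa\colon U_\R\to M$ carries the standard infinitesimal action to that of $\sigma$. For $x\in M$, the map
$$
f_x\colon\Omega_x\to M,\qquad f_x(g)=\sigma(g)\,h(g^{-1}x)
$$
is then locally constant. The set $\Omega_x$ is usually disconnected, so a second condition is needed.

\smallbreak\noindent(B)\enspace
The map $f_x$ is constant for all $x$ in a dense subset of $M$.

\begin{lemma}\label{criterion}
If {\rm(A)} and {\rm(B)} hold, then $\rho$ is conjugate to the standard action by a diffeomorphism which tends to the identity.
\end{lemma}

\begin{proof}
The maps $\sigma(g)hg^{-1}$ are defined on the open sets $gU_\R$, which cover $M$. By (B) and continuity they agree on overlaps. They define a smooth map $\bar h$ with $\bar h g=\sigma(g)\bar h$ for all $g\in G$. Finitely many compact subsets of these open sets cover $M$. So $\bar h$ tends to the identity, and in particular it is a diffeomorphism.
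\end{proof}

\section{Local rigidity}

We call the action of $\Gamma$ on $M$ \textit{locally rigid} if every perturbation satisfies the conclusion of Lemma~\ref{criterion}. There is then an integer $k$ such that every smooth action which is sufficiently $C^k$-close to the standard one, on a finite generating set, is $C^\infty$-conjugate to it.

\begin{theorem}\label{main}
Let $G$ be without compact factors and of real rank at least $2$, and let $\Gamma\subset G$ be an irreducible cocompact lattice. The action of $\Gamma$ on $M$ is locally rigid in each of the following cases.
\smallbreak\noindent{\rm(i)}\enspace
$M=X(\R)$, where $X$ is an attracting wonderful variety. If $\bG$ is split, $X$ may be any wonderful variety defined over $\R$.
\smallbreak\noindent{\rm(ii)}\enspace
$M=\PP(V)$, where $V$ is a non-trivial irreducible proximal representation whose image is not locally isomorphic to $SL_2(\R)$.
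\smallbreak\noindent{\rm(iii)}\enspace
$G$ is a complex group, and $M$ is the complex projective space of a non-trivial irreducible holomorphic representation whose image is not locally isomorphic to $SL_2(\C)$.
\end{theorem}

Factors of real rank $1$ are allowed, so $\Gamma$ need not have property (T). In case (iii) we take for $X$ the Weil restriction of the projective space. In all cases $X$ is attracting and has no non-zero invariant vector field. It is therefore enough to prove Proposition~\ref{normalform} and to check (A) and (B).

\begin{remark}
For flag manifolds the theorem gives nothing beyond \cite{KS}, where only $C^1$-closeness is required. We make no claim for non-cocompact lattices.
\end{remark}

\begin{remark}
One cannot replace ``wonderful'' by ``smooth, projective and spherical'' in the statement for split groups. Let $\chi$ be a non-trivial character of $\bP$, and let $X=\bG\times_{\bP}\PP^1$, where $p$ acts on $\PP^1$ by multiplication by $\chi(p)$. On real points one can replace $\chi(p)$ by $\chi(p)|\chi(p)|^t$, which gives a family of induced actions as in \cite{Stu}. The eigenvalues of a suitable $\R$-regular element of $\Gamma$ at its fixed points then vary with $t$.
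\end{remark}

\section{Proofs}

\subsection{Existence of normal forms}\label{proofnormal}

We prove Proposition~\ref{normalform}. Fix $a_0\in A^+$ such that $a_0^\chi\neq1$ for every non-zero $\chi$ in the group generated by the weights of $T_zX$. Let $B$ be the closed unit ball of $\R^n$. Choose $\mu$ with $\|a_0\|<\mu<1$. Then choose $r$ such that $\|a_0^{-1}\|\mu^{r+1}<1$, and such that the elements of $\W_0$ and of all $\W_\alpha$, $\alpha$ a root, have degree at most $r$.

\subsubsection{The suspension}

Embed $M$ in a Euclidean space, and let $\varpi$ be the retraction of a tubular neighbourhood. Choose a continuous compactly supported function $\theta\geq0$ on $G$ with $\sum_{\gamma}\theta(\gamma^{-1}g)=1$. Set
$$
\Psi_g(x)=\varpi\Big(\sum_{\gamma\in\Gamma}\theta(\gamma^{-1}g)\;g^{-1}\gamma\,\rho(\gamma)^{-1}x\Big).
$$
We have $\Psi_{\gamma g}\,\rho(\gamma)=\Psi_g$, and $\Psi_g$ tends to $g^{-1}$ uniformly for $g$ in compact sets. As $\Gamma$ is cocompact, all the $\Psi_g$ are well defined diffeomorphisms.

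Let $G$ act on the compact connected manifold $Z=\Gamma\backslash G$ by $p\cdot\Gamma g=\Gamma gp^{-1}$. For $y=\Gamma g$ put
$$
F(p,y)=\Psi_{gp^{-1}}\Psi_g^{-1}.
$$
This is a continuous cocycle: $F(p'p,y)=F(p',py)F(p,y)$. Moreover $F(p,y)$ tends to $p$, uniformly for $y\in Z$ and $p$ in compact sets.

\subsubsection{Jets at the sink}

\begin{lemma}\label{jets}
There are polynomial maps $c_y\colon\R^n\to\R^n$, continuous in $y\in Z$ and tending to the identity, such that for all $a\in A$ and $y\in Z$ the germ $c_{ay}^{-1}F(a,y)c_y$ fixes $0$ and has the same $r$-jet there as $a$.
\end{lemma}

\begin{proof}
\textit{The sink.} Lemma~\ref{section} gives a continuous map $w\colon Z\to\R^n$, tending to $0$, with $F(a,y)w(y)=w(ay)$ for $a\in A$.

The same equation holds for $u\in N$. Indeed, put $u_k=a_0^{-k}ua_0^k$ and $y_k=a_0^{-k}y$, so that $u_k\to1$ as $k\to\infty$. Then
\begin{align*}
F(u,y)w(y)&=F(a_0^k,u_ky_k)\,F(u_k,y_k)w(y_k),\\
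w(uy)&=F(a_0^k,u_ky_k)\,w(u_ky_k).
\end{align*}
For large $k$, the points $F(u_k,y_k)w(y_k)$ and $w(u_ky_k)$ lie in $B$. The maps $F(a_0,\cdot)$ are $\mu$-contractions of $B$ into itself, so the two left-hand sides coincide.

Let $J$ be the group of $r$-jets of diffeomorphisms of $(\R^n,0)$. After translating $w(y)$ to $0$, the jets of $F$ form a continuous cocycle $\beta\colon AN\times Z\to J$, and $\beta(p,y)$ tends to the jet of $p$.

Let $J_0$ be the centraliser of $A$ in $J$. It is a real algebraic group with Lie algebra $\W_0$. By the choice of $a_0$, Lemma~\ref{section} applies to the base point of $J/J_0$. Conjugating $\beta$ by a continuous map $Z\to J$ which tends to $1$, we may thus assume that $\beta(a,y)\in J_0$ for all $a\in A$.

\smallbreak\textit{Root vectors.}
Let $\mathcal V$ be the space of $r$-jets of vector fields vanishing at $0$. The group $AN$ acts continuously and linearly on $C^0(Z,\mathcal V)$ by
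$$
(pf)(py)=\beta(p,y)_*f(y).
$$
Let $\alpha$ be a positive root, $\xi\in\g_\alpha$ and $u_t=\exp t\xi$. Choose $H\in\mathfrak a$ with $\alpha(H)=-1$, and let $f_H$ be the constant map with value $Y^0(H)$. It is fixed by $A$.

Since the real rank is at least $2$, the group $A_\alpha=\exp(\ker\alpha)$ is non-compact. It has a dense orbit in $Z$ by Theorem~\ref{moore}. Hence the $A_\alpha$-fixed vectors of $C^0(Z,\mathcal V)$ form a space of dimension at most $\dim\mathcal V$. This space contains $f_H$ and is stable under $A$ and the $u_t$. On it we have $u_t=\exp tD_\xi$, for an operator $D_\xi$ with $aD_\xi a^{-1}=a^\alpha D_\xi$. In particular $D_\xi$ is nilpotent.

So $u_tf_H$ is a polynomial in $t$ of degree less than $\dim\mathcal V$. For $t\in[0,1]$ it tends uniformly to the constant map $Y^0(H)+tY^0(\xi)$. Consequently $D_\xi f_H$ tends to the constant map $Y^0(\xi)$. It is also an $A$-eigenvector of weight $\alpha$.

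Let $f_\xi$ be the component of $D_\xi f_H$ in the weight space $\W_\alpha\subset\mathcal V$. Put $b(a,y)=a^{-1}\beta(a,y)\in J_0$. Since $J_0$ preserves the weight spaces of $\mathcal V$, we obtain
\begin{equation}\label{eigen}
b(a,y)_*f_\xi(y)=f_\xi(ay).
\end{equation}

\smallbreak\textit{The frame.}
Take a basis $\xi_i\in\g_{\alpha_i}$ of $\mathfrak n$. Set $E=\bigoplus_i\W_{\alpha_i}$ and $f=(f_{\xi_i})\colon Z\to E$. The map $f$ tends to the constant $f^0=(Y^0(\xi_i))$. By Lemma~\ref{centraliser}, the stabiliser of $f^0$ in $J_0$ is discrete. So there are a neighbourhood $J_1$ of $1$ in $J_0$ and a small submanifold $S\ni f^0$ such that the action map $J_1\times S\to E$ is an open embedding. All points of its image have discrete stabilisers. Write
$$
f(y)=e(y)_*v(y),\qquad e(y)\in J_1,\quad v(y)\in S.
$$
The maps $e$ and $v$ are continuous, and $e$ tends to $1$.

Let $y_0$ have a dense $A$-orbit. By \eqref{eigen}, $f(Z)$ lies in the closure of $J_0f(y_0)$. This orbit is semi-algebraic, so its frontier consists of orbits of smaller dimension. Hence $f(Z)\subset J_0f(y_0)$.

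The orbit meets $S$ in a countable set, because the sets $J_1s$ with $s$ in the intersection are disjoint and open in the orbit. As $Z$ is connected, $v$ is constant. By \eqref{eigen}, the element $e(ay)^{-1}b(a,y)e(y)$ lies in the discrete stabiliser of $v$. It is continuous in $a$ and trivial for $a=1$, so it is always trivial. This means that $e(ay)^{-1}\beta(a,y)e(y)=a$.

We take for $c_y$ the polynomial of degree at most $r$ which represents the composite of our changes of coordinates.
\end{proof}

\subsubsection{Linearising charts}

Put $F_{a,y}=c_{ay}^{-1}F(a,y)c_y$. Lemma~\ref{sternberg}, applied to $F_{a_0,y}$, provides maps $\tau_y$ with $\tau_{a_0y}F_{a_0,y}=a_0\tau_y$. For $a\in A$, the family $a^{-1}\tau_{ay}F_{a,y}$ solves the same equation near $0$ and has the same $r$-jet. By uniqueness it equals $\tau_y$ near $0$.

Define $\phi_y=c_y\tau_y^{-1}$ on $\frac12B$, and extend it to $\R^n$ by
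$$
\phi_y=F(a_0^k,y)^{-1}\phi_{a_0^ky}\,a_0^k .
$$
We get smooth open embeddings $\phi_y\colon\R^n\to M$, continuous in $y$ and tending to the inclusion, such that
\begin{equation}\label{linear}
F(a,y)\phi_y=\phi_{ay}\,a\qquad(a\in A).
\end{equation}

\begin{lemma}\label{transition}
Let $u$ be a root element. The partially defined map $\psi_y=\phi_{uy}^{-1}F(u,y)\phi_y$ and its domain $O_y\subset\R^n$ do not depend on $y$.
\end{lemma}

\begin{proof}
The set of pairs $(y,x)$ with $x\in O_y$ is open. On it, $\psi_y(x)$ and its derivatives in $x$ are continuous.

Choose $a\neq1$ in the closure of $A^+$ which commutes with $u$. Its eigenvalues on $\R^n$ lie in $(0,1]$, and it acts ergodically on $Z$ by Theorem~\ref{moore}. By \eqref{linear},
$$
O_{ay}=aO_y,\qquad \psi_{ay}=a\psi_ya^{-1}.
$$

First let $e\in\R^n$ be fixed by $a$, and suppose that $Z_e=\{y:e\in O_y\}$ is not empty. This set is open and $a$-invariant, so it has full measure. Each Taylor coefficient of $\psi_y$ at $e$ is a continuous function $t$ on $Z_e$ satisfying $t(ay)=c\,t(y)$ for some constant $c>0$. It is zero by recurrence if $c\neq1$, and constant by ergodicity if $c=1$. So the Taylor series of $\psi_y$ at $e$ is constant on $Z_e$.

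In particular $e'=\psi_y(e)$ is constant. The closed condition $F(u,y)\phi_y(e)=\phi_{uy}(e')$ holds on a dense set, hence everywhere. Thus $Z_e=Z$.

Now let $x\in O_y$ be arbitrary. As $k\to\infty$, the points $a^kx$ and $a^k\psi_y(x)$ converge exponentially fast to fixed points $e$ and $e'$ of $a$. We have
$$
F(u,a^ky)\,\phi_{a^ky}(a^kx)=\phi_{ua^ky}(a^k\psi_y(x)).
$$
Passing to a limit point of the sequence $a^ky$, we see that $Z_e$ is not empty. So $Z_e=Z$. By compactness, some ball around $e$ is contained in $O_{y'}$ for all $y'$.

For any $y'$ we then have $a^kx\in O_{a^ky'}$ when $k$ is large. Hence $x\in O_{y'}$, and
$$
\psi_y(x)-\psi_{y'}(x)=a^{-k}\big(\psi_{a^ky}(a^kx)-\psi_{a^ky'}(a^kx)\big).
$$
The two maps on the right have the same Taylor series at $e$, and their derivatives are uniformly bounded near $e$. The bracket is therefore $O(|a^kx-e|^m)$ for every $m$. For large $m$ this beats the growth of $a^{-k}$, so $\psi_y(x)=\psi_{y'}(x)$.
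\end{proof}

\subsubsection{The action of $G$}

Put $\Phi_g=\Psi_g^{-1}\phi_{\Gamma g}$ for $g\in G$. These embeddings are continuous in $g$ and tend to $g|_{U_\R}$, uniformly for $g$ in compact sets. They satisfy
$$
\Phi_{\gamma ga}=\rho(\gamma)\,\Phi_g\,a\qquad(\gamma\in\Gamma,\ a\in A).
$$
Lemma~\ref{transition} says that, when $g^{-1}g'$ is a root element,
\begin{equation}\label{glue}
\Phi_g(x)=\Phi_{g'}(x')\quad\Longrightarrow\quad\Phi_{pg}(x)=\Phi_{pg'}(x')\mbox{ for all }p\in G.
\end{equation}

\begin{lemma}\label{chains}
Let $C\subset G$ be compact. Then \eqref{glue} holds for all $g,g'\in C$ and all $x,x'\in B$.
\end{lemma}

\begin{proof}
Call a finite sequence in $G$ a \textit{chain} if each term is obtained from the previous one by right multiplication by a root element. By Chow's theorem, any element close enough to a given $g$ is joined to $g$ by a chain lying in a prescribed neighbourhood of $g$.

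Let $m\in M$. Any two elements $g,g'$ of $\Omega_m$ are joined by a chain in $\Omega_m$. To see this, take a chain from $g$ to $g'$ in $G$. Since $\Omega_m$ is open and dense, we can move the chain into $\Omega_m$ by an arbitrarily small left translation. We then join its ends to $g$ and $g'$.

Suppose the lemma fails for infinitely many $j$, at $(g_j,g_j',x_j,x_j')$. We may assume that these data converge to $(g,g',x,x')$. The points $m_j=\Phi_{g_j}(x_j)$ converge to $m=gx=g'x'$, and $g,g'\in\Omega_m$. By the above, $g_j$ and $g_j'$ are joined by chains lying in a fixed compact subset of $\Omega_m$. For large $j$, the point $m_j$ lies in $\Phi_{g''}(\R^n)$ for every $g''$ in this compact set. Applying \eqref{glue} at each step of the chain gives a contradiction.
\end{proof}

Choose a finite set $C_0\ni1$ such that the interiors of the sets $gB$, $g\in C_0$, cover $M$. The interiors of the $\Phi_g(B)$ then cover $M$ too. Let $C_1$ be a compact symmetric neighbourhood of $1$, and $C=C_1C_0$. By Lemma~\ref{chains}, the formula
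$$
\sigma(p)\Phi_g(x)=\Phi_{pg}(x)\qquad(g\in C,\ x\in B)
$$
defines a smooth map $\sigma(p)\colon M\to M$ for each $p\in G$. Evaluating on $\Phi_g(B)$ for $g\in C_0$, we find $\sigma(p)\sigma(p')=\sigma(pp')$ for $p'\in C_1$. So $\sigma$ is an action of $G$. It extends $\rho$ and is continuous in $p$. Moreover $\sigma(p)$ tends to $p$, uniformly on compact sets.

For regularity in $p$ we use the averaging argument of \cite{BM}. Let $\iota$ be the embedding of $M$ in a Euclidean space. Let $\delta$ be a smooth approximate identity on $G$, fixed so that $\int\delta(g)\iota(gx)\,dg$ is an embedding. Then $\iota_\sigma(x)=\int\delta(g)\iota(\sigma(g)x)\,dg$ is an embedding too, and
$$
\iota_\sigma(\sigma(p)x)=\int\delta(gp^{-1})\,\iota(\sigma(g)x)\,dg .
$$
Hence $\sigma$ is smooth on $G\times M$ and tends to the standard action.

Put $\phi=\Phi_1$. Given $x\in\R^n$, choose $a\in A$ with $ax\in B$. Then $\Phi_p(x)=\Phi_{pa^{-1}}(ax)=\sigma(pa^{-1})\phi(ax)$ for all $p$, so $\Phi_p=\sigma(p)\phi$ on $\R^n$. In particular $\phi$ is $A$-equivariant, and its image is the basin of attraction of $\phi(0)$ for $\sigma(a_0)$.

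Finally, the connected group $\sigma(T_c)$ commutes with $\sigma(A)$. So it fixes the isolated fixed point $\phi(0)$ and preserves its basin. The average
$$
\eta=\int_{T_c}t^{-1}\phi^{-1}\sigma(t)\phi\;dt
$$
commutes with $A$ and tends to the identity, so $\eta\in\mathcal R$. The embedding $\phi\eta^{-1}$ is $T_cA$-equivariant. This proves Proposition~\ref{normalform}.\qed

\subsection{Wonderful varieties}

Let $X$ be wonderful and attracting, and keep the notation of Section~\ref{wonderful}.

\subsubsection{Condition {\rm(A)}}

We first work over $\C$. The weights of $A$ on $\mathfrak q=\mathrm{Lie}\,\bQ$ are negative on $A^+$, so $Y(\mathfrak q)$ acts locally nilpotently on $\C[U]$. It integrates to an algebraic action $*$ of $\bQ$ on $U$. The map $qs\mapsto q*s$, for $q\in\bQ$ and $s\in\Sigma$, is $\bT$-equivariant and tends to the identity. It is thus an automorphism of $U$. Conjugating by it, we may assume that
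$$
Y=Y^0\quad\mbox{on }\mathfrak q+\mathfrak t .
$$

Let $x_0\in\Sigma$ be the point where all $s_i$ equal $1$. The set $O=\{s_1\cdots s_d\neq0\}\subset U$ is the orbit of $x_0$ under $\bQ\bT$. The stabiliser of $x_0$ in $\bQ\bT$ is a subgroup $\bT_0$ of $\bT$.

\smallbreak\textit{The generic isotropy algebra.}
Let $\mathfrak h^0$ and $\mathfrak h$ be the isotropy algebras of $x_0$ for $Y^0$ and $Y$. Both have codimension $n$, and $\mathfrak h$ tends to $\mathfrak h^0$. Being its own normaliser is an open condition on a subalgebra, so $\mathfrak h$ has this property by (W1). Also $\mathfrak q+\mathfrak t+\mathfrak h=\g_\C$. Hence $\mathfrak h$ is the Lie algebra of the selfnormalising spherical subgroup $N_{\bG}(\mathfrak h)$.

By (W2), the subalgebras of this kind and of codimension $n$ form finitely many orbits in the Grassmannian. All these orbits have dimension $n$, so none of them meets the closure of another. Therefore $\mathfrak h$ is conjugate to $\mathfrak h^0$.

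The map which sends a point of the open orbit of $X$ to its isotropy algebra is a local isomorphism onto the orbit of $\mathfrak h^0$. So a fixed small neighbourhood of $x_0$ contains exactly one point $x_1$ whose isotropy algebra for $Y^0$ is $\mathfrak h$, and $x_1$ tends to $x_0$.

The group $\bT_0$ normalises $\mathfrak h$. Its maximal compact subgroup keeps $x_1$ near $x_0$, so it fixes $x_1$ by uniqueness. By Zariski density, $\bT_0$ fixes $x_1$. Since $x_1\in O$, the formula
$$
\pi(px_0)=px_1\qquad(p\in\bQ\bT)
$$
defines a $\bQ\bT$-equivariant automorphism $\pi$ of $O$, which tends to the identity.

Two transitive infinitesimal actions with the same isotropy algebra are locally isomorphic. The local isomorphism from $(Y,x_0)$ to $(Y^0,x_1)$ commutes with $\mathfrak q+\mathfrak t$, so it agrees with $\pi$. Thus $\pi_*Y=Y^0$ on $O$. Note also that $s_i\circ\pi$ is a non-zero multiple of $s_i$.

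\smallbreak\textit{The boundary.}
We show that $\pi$ is an automorphism of $U$. As $X$ is complete, the birational map $\pi\colon U\dashrightarrow X$ is defined at a general point of the divisor $E_i=\{s_i=0\}$. We claim that it does not contract $E_i$.

Suppose first that some field $Y(\xi)$ is not tangent to $E_i$. The rank of $d\pi$ is constant along the flow lines of $Y(\xi)$, and the flow line through a general point of $E_i$ enters $O$. So $\pi$ is \'etale at that point.

Suppose next that all fields $Y(\xi)$ are tangent to $E_i$. Then the closure of $\pi(E_i)$ is irreducible and $\bG$-stable, hence equal to $\bigcap_{k\in I}X_k$ for some $I$. It meets $U$, and $s_k$ vanishes on it exactly when $k=i$. So it is $X_i$. This proves the claim.

Consider now the algebra
$$
R=\{f\in\C[O]: f\circ\pi\in\C[U]\}.
$$
By the claim, it consists of the functions on $O$ which are regular along certain prime divisors of $X$ contained in $X\setminus O$. There are finitely many such divisors. So $R$ takes only finitely many values as $j$ varies.

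Let $R_*$ be a value taken infinitely often. Its $\bT$-weight spaces have the same finite dimensions as those of $\C[U]$. Let $f\in\C[U]$ be a $\bT$-eigenfunction. For infinitely many $j$, the function $f\circ\pi^{-1}$ lies in a fixed weight space of $R_*$, and it tends to $f$. Hence $f\in R_*$. So $\C[U]\subset R_*$, and equality follows by comparing dimensions. Thus $R=\C[U]$ for large $j$, and $\pi$ is an automorphism of $U$.

\smallbreak\textit{Reality.}
Undoing the first conjugation, we have a complex automorphism $\kappa$ of $U$ which commutes with $A$, tends to the identity, and satisfies $\kappa_*Y^0=Y$. Its complex conjugate $\bar\kappa$ has the same properties. Then $\bar\kappa^{-1}\kappa$ preserves the isotropy algebra of each point, so it is the identity near $x_0$. Hence $\kappa$ is real, and (A) holds.

\subsubsection{Condition {\rm(B)}}

The real points of the open $\bG$-orbit are dense in $M$ and form finitely many $G$-orbits. Since $f_{px}(pg)=\sigma(p)f_x(g)$, it suffices to treat one point $x$ in each of them.

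The set $\Omega_x$ has finitely many components. Choose an element $g_i$ in each. The points $f_x(g_i)$ tend to $x$. The isotropy algebra of each of them for $\sigma$ equals the isotropy algebra of $x$ for the standard action.

Near $x$, consider the map which sends a point to its isotropy algebra for $\sigma$. It tends to the corresponding map for the standard action, which is an immersion by (W1). So it is injective on a fixed neighbourhood of $x$, and the points $f_x(g_i)$ coincide. This proves (B), and Theorem~\ref{main}\,(i).\qed

\subsection{Projective spaces}

Keep the notation of Section~\ref{projective}, with $\dim\mathcal F\geq2$. In particular $n\geq2$.

\subsubsection{Condition {\rm(A)}}

\begin{lemma}\label{vanishing}
We have $H^0(\g_\C,\W_\C)=H^1(\g_\C,\W_\C)=0$.
\end{lemma}

\begin{proof}
We use only that $V_\C$ is an irreducible $\g_\C$-module, that $\ell$ is a lowest weight vector of its dual, and that $\dim\mathcal F\geq2$.

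Let $\mathcal T$ be the tangent bundle of $X$. Then $\W_\C$ is the space of sections of $\mathcal T$ with poles along $D$. For $\xi\in\g_\C$, let $\nu(\xi)$ be the restriction of the linear form $\xi\ell$ to $D$. The common zeros of the $\nu(\xi)$ form a linear subspace of codimension $\dim\mathcal F\geq2$ in $D$, possibly empty.

Suppose $\zeta$ has a pole of order $m\geq1$, with leading part $\bar\zeta\in H^0(D,\mathcal T(m)|_D)$. Then the part of order $m+1$ of $\xi\zeta$ is $-m\,\nu(\xi)\bar\zeta$. So an invariant field has no pole, and it vanishes by Schur's lemma.

Let $c$ be a $1$-cocycle, and let $m$ be the largest order of a pole of a field $c(\xi)$. Suppose $m\geq1$. The terms of order $m+1$ in the cocycle identity give
$$
\nu(\xi)\,\bar c(\eta)=\nu(\eta)\,\bar c(\xi).
$$
Hence $\bar c(\xi)=\nu(\xi)w$ for all $\xi$, where $w$ is a section of $\mathcal T(m-1)|_D$ away from the common zeros of the $\nu(\xi)$. By Hartogs' theorem $w$ extends to $D$. Since $H^1(\PP^n,\mathcal T(m-2))=0$, it lifts to a section $\tilde w$ of $\mathcal T(m-1)$.

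If $m\geq2$, we can lower $m$ by subtracting from $c$ a multiple of the coboundary of $\tilde w/\ell^{m-1}$.

If $m=1$, write $c(\xi)=(\xi\ell/\ell)\,\tilde w+c_0(\xi)$ with $c_0(\xi)$ regular. The map $\xi\mapsto\xi\ell/\ell$ is a cocycle. So the cocycle identity for $c$ shows that
$$
(\xi\ell/\ell)\,\eta\tilde w-(\eta\ell/\ell)\,\xi\tilde w
$$
is regular. Let $\mathfrak b^-$ be a Borel subalgebra stabilising $[\ell]$. Taking $\xi\in\mathfrak b^-$ and $\nu(\eta)\neq0$, we find that $\xi\tilde w$ vanishes on $D$. So $w$ is a $\mathfrak b^-$-invariant element of
$$
H^0(D,\mathcal T|_D)=\mathrm{Hom}(\ker\ell,V_\C)/\C\,\mathrm{id}.
$$
Represent it by a weight-preserving linear map. This map commutes with the negative root vectors, because $\C\,\mathrm{id}$ has weight $0$. Subtracting a scalar, we may assume that it kills the lowest weight line. Its image is then a $\mathfrak b^-$-submodule which does not contain that line, so it is zero. Thus $w=0$, contradicting $m=1$.

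We are left with $m=0$. Then $c$ has values in $\mathfrak{sl}(V_\C)$, and it is a coboundary by Whitehead's lemma.
\end{proof}

We conclude as in \cite{We,NR}. The graded realisations form an algebraic subset of a finite-dimensional vector space. The kernel of the differential of its equations at $Y^0$ is the space of cocycles of weight $0$. By Lemma~\ref{vanishing}, these are the coboundaries of the elements of $\W_0$. They form the tangent space to the orbit $\mathcal R\,Y^0$. By the implicit function theorem, every graded realisation near $Y^0$ is $\kappa_*Y^0$ with $\kappa\in\mathcal R$ near the identity. This is (A).

\subsubsection{Condition {\rm(B)}}

Here $D$ denotes the real hyperplane. We shall extend $h$ across $D$, outside a subspace of codimension at least $2$ in $M$.

\smallbreak\textit{The complement of the chart.}
Choose a Euclidean norm on $V$ for which the weight spaces are orthogonal. At $[v]\in D$, with $|v|=1$, the element $a_0$ preserves the normal direction and expands it by $a_0^\lambda/|a_0v|>1$. It expands tangent vectors to $D$ by at most $\|a_0|_{\ker\ell}\|/|a_0v|$, which is strictly smaller. So Theorem~\ref{hps} applies. It gives a fixed neighbourhood $\mathcal N$ of $D$ and a $\sigma(a_0)$-invariant $C^1$ hypersurface $D'$, which tends to $D$ in the $C^1$ topology.

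The compact set $M\setminus\mathcal N\subset U_\R$ is contained in the basin $h(U_\R)$. Every point outside $D'$ eventually leaves $\mathcal N$ under $\sigma(a_0)$. Therefore
$$
M\setminus h(U_\R)=D'.
$$

\smallbreak\textit{Crossing $D$.}
Let $y_0\in D$ be a point where the vector field of some $\xi\in\g$ is transverse to $D$, and put $u_t=\exp t\xi$. Fix $\epsilon>0$ such that $u_ty\notin D$ for $0<|t|\leq2\epsilon$ and all $y\in D$ near $y_0$. On a fixed neighbourhood of $y_0$ in $M$, define
$$
h_\pm=\sigma(u_{\mp\epsilon})\,h\,u_{\pm\epsilon}.
$$
These maps tend to the identity, and they carry the standard infinitesimal action to that of $\sigma$. Each agrees with $h$ on one side of $D$.

Both send $D$ into $D'$. Indeed, as $t\to0^\pm$ the point $u_ty$ leaves every compact subset of $U_\R$. So $h(u_ty)$ leaves every compact subset of $h(U_\R)$, while it converges to $h_\pm(y)$.

Near $y_0$, the hypersurfaces $D'$, $h_+(D)$ and $h_-(D)$ are graphs over $D$. They therefore coincide on a fixed smaller neighbourhood. On a fixed neighbourhood of $y_0$, the map $\vartheta=h_+^{-1}h_-$ thus preserves $D$ and commutes with the standard infinitesimal action.

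We claim that $\vartheta$ is the identity on $D$ there. Let $y\in D$ lie in this neighbourhood, and let $g\in G$ be close to $1$ with $(g\ell)(y)=0$. Then $g^{-1}y\in D$, so
$$
g^{-1}\vartheta(y)=\vartheta(g^{-1}y)\in D.
$$
In other words, the hyperplane $\vartheta(y)^\perp$ contains all real points near $[\ell]$ of the hyperplane section $\mathcal F\cap y^\perp$.

The variety $\mathcal F$ is smooth, has dimension at least $2$, and spans $\PP(V_\C^*)$. By Bertini's theorem, $\mathcal F\cap y^\perp$ is smooth and irreducible and spans $y^\perp$, for all $y$ in a non-empty $\bG$-stable Zariski open subset of $X$. This open set meets $D$ densely, since the translates of $D$ are Zariski dense in $X$. For such $y$, the real points near $[\ell]$ are Zariski dense in $\mathcal F\cap y^\perp$. Hence $\vartheta(y)^\perp=y^\perp$, that is, $\vartheta(y)=y$. The claim follows by continuity.

Flowing along $\xi$, we get $h_+=h_-$ near this piece of $D$. So $h$ extends smoothly to a neighbourhood of $y_0$.

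\smallbreak\textit{Conclusion.}
Choose a simple root $\alpha$ with $V_{\lambda-\alpha}\neq0$, and put $L=\PP(V_{\lambda-\alpha})\subset D$. A non-zero vector of $V_{\lambda-\alpha}$ is not killed by $\mathfrak n$. So some $\xi\in\g_\alpha$ sends it to a non-zero vector of $V_\lambda$, and the previous step applies at every point of $L$. By compactness, $h$ extends smoothly to a neighbourhood of $L$.

Choose $a\in A^+$ with $a^\alpha<a^\beta$ for all other simple roots $\beta$. Let $L'$ be the projectivisation of the sum of the weight spaces other than $V_\lambda$ and $V_{\lambda-\alpha}$. It has codimension at least $2$ in $M$. For $y\in D\setminus L'$, the points $a^ky$ approach $L$. Since $h=\sigma(a)^{-k}ha^k$, the map $h$ extends smoothly to $M\setminus L'$. The extension still intertwines the infinitesimal actions.

So $f_x$ extends to a locally constant map on $\{g\in G:g^{-1}x\notin L'\}$. By Sard's theorem, for almost every $x$ the map $g\mapsto g^{-1}x$ is transverse to $L'$. That set is then the complement of a closed submanifold of codimension at least $2$ in $G$, hence connected. This proves (B), and Theorem~\ref{main}\,(ii).\qed

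\subsubsection{The complex case}

In case (iii) we have $\g_\C=\g_1\oplus\g_2$ and $U=U_1\times U_2$. Here $U_i$ is the big cell in the projective space of an irreducible $\g_i$-module. Let $\W^{(i)}$ be the space of polynomial vector fields on $U_i$. Then
$$
\W_\C=\big(\W^{(1)}\otimes\C[U_2]\big)\oplus\big(\C[U_1]\otimes\W^{(2)}\big).
$$
The proof of Lemma~\ref{vanishing} applies to each pair $(\g_i,\W^{(i)})$. By the K\"unneth formula, $H^1(\g_\C,\W_\C)=0$, and (A) follows as before.

Each $\Omega_x$ is a non-empty Zariski open subset of the complex group $G$, so it is connected. Thus (B) is automatic. This proves Theorem~\ref{main}\,(iii).\qed

\appendix
\section{Tools from dynamics}

The results below are classical. We give short proofs of the two lemmas, because we need their dependence on $j$. As before, $Z=\Gamma\backslash G$.

\subsection{Ergodicity}

\begin{theorem}[Moore \cite{Mo}]\label{moore}
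Every closed non-compact subgroup of $G$ acts ergodically on $Z$. In particular, it has a dense orbit.
\end{theorem}

\subsection{Invariant sections and hypersurfaces}

\begin{lemma}\label{section}
Let $A$ act smoothly on a manifold $W$ and fix a point $w_0$. Suppose that $a_0$ has no eigenvalue of modulus $1$ on $T_{w_0}W$. Let $F\colon A\times Z\to\mathrm{Diff}(W)$ be a continuous cocycle which tends to this action, uniformly on compact sets. Then there is a continuous map $w\colon Z\to W$, tending uniformly to $w_0$, such that $F(a,y)w(y)=w(ay)$ for all $a$ and $y$.
\end{lemma}

\begin{proof}
In a chart centred at $w_0$, write $F(a_0,y)v=\Lambda v+\epsilon_y(v)$, where $\Lambda$ is the differential of $a_0$. The operator $w\mapsto w\circ a_0-\Lambda w$ is invertible on $C^0(Z,T_{w_0}W)$, by geometric series on the contracted and expanded subspaces. The maps $\epsilon_y$ have small Lipschitz constants on a fixed small ball, and $\epsilon_y(0)$ tends to $0$. By the contraction principle, the equation for $a_0$ has a unique solution $w$ in that ball, and $w$ tends to $0$.

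For $a$ in a compact neighbourhood of $1$, the map $y\mapsto F(a,a^{-1}y)w(a^{-1}y)$ is another solution in the same ball. So it equals $w$. These elements $a$ generate $A$.
\end{proof}

\begin{theorem}[\cite{HPS}, Theorem~4.1]\label{hps}
Let $f$ be a diffeomorphism of $M$ preserving a compact hypersurface $D$ and a line field transverse to it. Suppose that, at each point of $D$, the expansion along this line is greater than $1$ and greater than the norm of $df|_{TD}$. Then $D$ has an open neighbourhood $\mathcal N$ with the following property. For every $f'$ sufficiently $C^1$-close to $f$, the points whose forward $f'$-orbit stays in $\mathcal N$ form a compact invariant $C^1$ hypersurface. It tends to $D$ in the $C^1$ topology as $f'$ tends to $f$.
\end{theorem}

\subsection{Linearisation (after \cite{St,GK})}

Let $a_0$, $\mu$, $r$ and $B$ be as in Section~\ref{proofnormal}.

\begin{lemma}\label{sternberg}
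Let $F_y\colon B\to\R^n$, $y\in Z$, be a continuous family of smooth maps tending uniformly to $a_0$. Suppose each $F_y$ has the same $r$-jet at $0$ as $a_0$. Then there is a continuous family of smooth maps $\tau_y\colon B\to\R^n$, tending to the identity, which have the $r$-jet of the identity at $0$ and satisfy $\tau_{a_0y}F_y=a_0\tau_y$. On any smaller ball around $0$, it is the only continuous family with these last two properties.
\end{lemma}

\begin{proof}
We have $\|dF_y\|\leq\mu$ on $B$. Put $F_y^{(k)}=F_{a_0^{k-1}y}\cdots F_y$. Every derivative of $F^{(k)}_y$ is $O(\mu^k)$. This follows by induction on the order $m$, since for $m\geq2$ the chain rule gives
$$
\|d^mF^{(k+1)}_y\|\leq\mu\,\|d^mF^{(k)}_y\|+O(\mu^{2k}).
$$
The maps $F_y-a_0$ vanish to order $r+1$ at $0$. So every derivative of
$$
a_0^{-k-1}F_y^{(k+1)}-a_0^{-k}F_y^{(k)}=a_0^{-k-1}(F_{a_0^ky}-a_0)\circ F_y^{(k)}
$$
is $O(\|a_0^{-1}\|^k\mu^{k(r+1)})$, uniformly in $y$ and $j$. Hence $\tau_y=\lim_ka_0^{-k}F_y^{(k)}$ exists in the $C^\infty$ topology, uniformly in $y$ and $j$. It has the required properties.

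If $\tau'$ is another solution, then
$$
\tau_y-\tau'_y=a_0^{-k}(\tau_{a_0^ky}-\tau'_{a_0^ky})\circ F^{(k)}_y
$$
for all $k$. The right-hand side satisfies the same estimate, so $\tau'=\tau$.
\end{proof}

\end{document}
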